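\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}\newcommand{\QQ}{\mathbf Q}
\newcommand{\M}{\mathcal M}\newcommand{\LL}{\mathcal L}\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}

\title{Reflected Brownian particles with unequal diffusivities\\ and the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
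\begin{document}
\maketitle

\begin{abstract}
We study Brownian particles on the line with one-sided collisions, whose diffusion coefficients form an arbitrary positive periodic sequence. Unless the sequence is constant, the skew-symmetry condition fails, and neither a stationary distribution nor an exact formula is known. We prove that these systems satisfy strong KPZ universality, with no parameter tuned or assumed small. The fluctuation and wandering exponents are $1/3$ and $2/3$, particles started from the packed configuration have GUE Tracy--Widom fluctuations, and the associated passage times converge to the directed landscape. The normalization contains an effective diffusivity, which we show to be slowly varying and to lie between the smallest and largest diffusivity in the system.

The proof combines a Gaussian integration by parts identity supported where two geodesics branch, a resampling argument showing that the neighborhood of this point decouples from macroscopic observables, and an interpolation with the directed landscape.
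\end{abstract}

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) universality conjecture has a weak and a strong form. The weak form predicts convergence to the KPZ equation when the asymmetry of a model is sent to zero at a suitable rate. The strong form concerns a fixed model. It predicts fluctuations of order $t^{1/3}$, correlations on the scale $t^{2/3}$, and convergence to the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}, whatever the microscopic details.

Banerjee, Budhiraja and Rudzis \cite{BBR} recently proved the weak form for Brownian particles that interact through collision local times. Their particles are identical, and two algebraic consequences of this drive the proof: the gaps have a product stationary law, and an exponential transform cancels the local times. In this article we prove the strong form for systems in which no such structure is available. We take the collisions to be one-sided, and give each particle its own diffusion coefficient:
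\begin{equation}\label{eq:sde}
dX_i(t)=\sigma_i\,dB_i(t)+dL_{(i-1,i)}(t),\qquad X_{i-1}(t)\le X_i(t).
\end{equation}
Here the $B_i$ are independent standard Brownian motions, and $L_{(i-1,i)}$ is nondecreasing and grows only when $X_{i-1}=X_i$. The sequence $(\sigma_i)$ is positive and periodic, with period $k$, and is otherwise arbitrary.

Suppose for instance that particles $1,2,\dots$ start at the origin, and choose the unit of length so that $X_{kn}(n)/n\to2$. Our main result, Theorem~\ref{thm:main}, implies that
\begin{equation}\label{eq:TW}
\frac{X_{kn}(n)-2n}{\chi_n^{2/3}\,n^{1/3}}\ \Longrightarrow\ \mathrm{TW}_{\mathrm{GUE}} .
\end{equation}
The effective diffusivity $\chi_n$ is a weighted average of $\sigma_1^2,\dots,\sigma_k^2$, defined in \eqref{eq:chi}. The theorem identifies the whole space-time limit as the directed landscape, and Corollary~\ref{cor:particles} treats general initial configurations.

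\subsection{Background and comparison with related work}

Brownian particles with rank-dependent coefficients and asymmetric collisions were introduced in \cite{KPS}. The gaps of a finite system form a reflected Brownian motion in an orthant, whose stationary law has product form only under the skew-symmetry condition of \cite{HW}. For \eqref{eq:sde} this condition forces the periodic sequence $(\sigma_i)$ to be constant. In that case the system is Brownian last-passage percolation. It is exactly solvable \cite{Bar,GTW,WFS}, and it converges to the KPZ fixed point \cite{NQR} and to the directed landscape \cite{DOV}.

The other known landscape limits concern solvable models \cite{DV,ACH,Wu} or vanishing perturbations of them \cite{QS,DZ}. Tracy--Widom limits for general last-passage weights are known in thin rectangles \cite{BM}, where the model can be coupled to the solvable Brownian one. The exponents $1/3$ and $2/3$ are known for some non-solvable models \cite{BKS,LNS}, all of which have product stationary measures. We are not aware of an earlier proof of either the exponents or the limit law for a fixed model that is not solvable and whose stationary measure is unknown.

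The closest work in method is the proof by Gu and Quastel \cite{GQ}, through Stein's equation, that Brownian motion is invariant for the KPZ equation. Versions for the O'Connell--Yor polymer and Brownian last-passage percolation, which relate covariances to coalescence, appear in \cite{RSZZ,GQX}. Proposition~\ref{prop:ibp} adapts their cancellation. We use dilations in place of translations, and observe that the identity survives when the $\sigma_i$ differ.

Several other ideas are borrowed. The multiscale count in Lemma~\ref{lem:many} follows Kesten's treatment of arm separation in percolation \cite{Kes}. Forcing geodesics to merge by favorable events goes back at least to \cite{BSS}. The interpolation in Section~\ref{sec:char} is inspired by \cite{QS,DZ} and by the skew time reversibility of \cite{MQR}. The transform computed in Lemma~\ref{lem:burke} is an analogue of the identity of Rains and of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}.

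\subsection{Proof of the landscape limit: key steps}

The solution of \eqref{eq:sde} is a last-passage time. In Section~\ref{sec:ibp} we show that its increments satisfy Stein's equation with a random variance. This variance is essentially $\sigma_{i^*}^2$, where $i^*$ is the line on which two geodesics branch. It is bounded, so increments are diffusive. Brownian scaling gives the curvature of the mean exactly, and the exponents and tightness follow in Section~\ref{sec:fluct}.

The main difficulty is that $\sigma_{i^*}^2$ is read at a single line, so that no law of large numbers applies to it. In Section~\ref{sec:dec} we prove that its conditional mean, given all macroscopic information, is nevertheless constant. We modify the noise in a small box so that both geodesics pass through prescribed gates. By the coalescence estimate of Section~\ref{sec:coal}, this replaces the branch point by a fresh one, while macroscopic passage times hardly change.

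Stein's equation then shows that every subsequential limit preserves Brownian motion. In Section~\ref{sec:char} we use this to exchange the limit with the directed landscape, one thin time slab after another.

\subsection{Notation}

Constants $C,c>0$ may change from line to line. They depend on $(\sigma_i)$ and on parameters that have been fixed. A process $Z$ has \emph{diffusive increments} if $\PP(|Z(z)-Z(z')|>v|z-z'|^{1/2})\le Ce^{-cv^2}$ for all $z,z',v$. We write $\LL(x,s;y,t)$, $s<t$, for the directed landscape. A \emph{wedge function} is a function on $\RR$ that equals $-\infty$ outside a nonempty finite set, on which it is finite. Convergence of random fields is in distribution, uniformly on compact sets.

\section{Model and Main Results}

Fix $k\ge2$ and positive numbers $(\sigma_i)_{i\in\ZZ}$ with $\sigma_{i+k}=\sigma_i$. Let $W_i=\sigma_iB_i$, with $B_i$ two-sided. For integers $m<n$ and reals $s\le t$, a \emph{path} from $(s,m)$ to $(t,n)$ is a sequence $s=t_{km}\le t_{km+1}\le\dots\le t_{kn}=t$. It occupies the interval $[t_{i-1},t_i]$ on \emph{line} $i$, and its position at \emph{level} $l$ is $t_{kl}$. Two paths \emph{meet} on line $i$ if their intervals on that line intersect. Let
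\[
G(s,m;t,n)=\max\sum_{i=km+1}^{kn}\big(W_i(t_i)-W_i(t_{i-1})\big),
\]
the maximum being over paths. A maximizer is a \emph{geodesic}.

By Skorokhod's formula, the system \eqref{eq:sde} with particles $1,2,\dots$ started at $0$ satisfies $X_{kn}(t)=G(0,0;t,n)$. For a nondecreasing initial configuration $(x_j)_{j\in\ZZ}$ we use the solution constructed as in \cite[Chapter 2]{WFS}. That is, $X_i(t)$ is the supremum over $j\le i$ of $x_j$ plus the passage time across lines $j,\dots,i$ during $[0,t]$.

Brownian scaling gives $\EE G(0,0;t,n)=a_n\sqrt t$ with $a_n>0$. Concatenation of paths shows that $a_n^2$ is superadditive, and the Sudakov--Fernique comparison with constant coefficients gives $a_n\le C\sqrt n$. After multiplying all $\sigma_i$ by one constant, we assume throughout that
\[
\lim_n a_n/\sqrt n=\sup_n a_n/\sqrt n=2 .
\]

\begin{theorem}[KPZ exponents]\label{thm:exp}
Let $G_n=G(0,0;n,n)$, and let $\gamma(l)$ be the position of its geodesic at level $l$. For all $n,v\ge1$,
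\begin{equation}\label{eq:tails}
\PP\big(|G_n-2n|>vn^{1/3}\big)\le Ce^{-cv^{3/2}},\qquad
\PP\Big(\max_l|\gamma(l)-l|>vn^{2/3}\Big)\le Ce^{-cv^3}.
\end{equation}
Moreover $\Var G_n\ge cn^{2/3}$.
\end{theorem}

For $s<t$ in $N^{-1}\ZZ$, define
\[
\M_N(x,s;y,t)=\frac{G(sN+2xN^{2/3},sN;\,tN+2yN^{2/3},tN)-2(t-s)N-2(y-x)N^{2/3}}{N^{1/3}},
\]
with value $-\infty$ if there is no path, and interpolate linearly in $s$ and $t$. Let $i^*$ be the last line on which the geodesics from $(0,0)$ to $(N,N)$ and to $(N+2N^{2/3},N)$ meet, and put
\begin{equation}\label{eq:chi}
\chi_N=\EE\,\sigma_{i^*}^2\in[\min_i\sigma_i^2,\ \max_i\sigma_i^2].
\end{equation}

\begin{theorem}[Convergence to the directed landscape]\label{thm:main}
As $N\to\infty$,
\[
\chi_N^{-2/3}\M_N\big(\chi_N^{1/3}x,s;\chi_N^{1/3}y,t\big)\ \Longrightarrow\ \LL(x,s;y,t).
\]
Furthermore, $\chi_{\lfloor\lambda N\rfloor}/\chi_N\to1$ for every $\lambda>0$.
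\end{theorem}

Evaluation at $(0,0;0,1)$ gives \eqref{eq:TW}. For the bi-infinite system with initial configuration $x^N$, set
\[
f_N(x)=\frac{x^N_{km}-m}{N^{1/3}},\qquad \mathfrak h_N(t,y)=\frac{X_{kn}(tN)-tN-n}{N^{1/3}},
\]
where $m=\lfloor-2xN^{2/3}\rfloor$ and $n=\lfloor tN-2yN^{2/3}\rfloor$.

\begin{corollary}[KPZ fixed point]\label{cor:particles}
Suppose that $f_N$ converges locally uniformly to a continuous $f$, and that $f_N(x)\le K(1+|x|)$ for some $K$. Along any subsequence on which $\chi_N\to\chi$, and on $t>0$,
\[
\mathfrak h_N(t,y)\ \Longrightarrow\ \sup_x\big\{f(x)+\chi^{2/3}\LL(\chi^{-1/3}x,0;\chi^{-1/3}y,t)\big\}.
\]
\end{corollary}

Other particle densities reduce to this one by Brownian scaling. Random initial data, such as the exponential gaps of \cite{BBR}, are covered by conditioning.

\begin{remark}
We do not prove that $\chi_N$ converges, although we expect it to. This affects only the normalization. For example, $(G_n-\EE G_n)/\sqrt{\Var G_n}$ converges along the full sequence to the standardized Tracy--Widom law. We also do not treat collisions in which both particles are pushed, since our proof uses the variational formula.
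\end{remark}

\section{An integration by parts identity}\label{sec:ibp}

In this section, for paths starting at $(0,0)$, we allow $W_1(t)$ to be replaced by $W_1(t)+A\sqrt t$ with $A\ge0$. This is needed once, in Lemma~\ref{lem:nondeg}.

\begin{lemma}\label{lem:geo}
For fixed endpoints, the geodesic is almost surely unique and occupies an interval of positive length on each line. If two unique geodesics meet on lines $i<j$, they have the same $t_i,\dots,t_{j-1}$.
\end{lemma}

\begin{proof}
A continuous Gaussian process on a compact space, whose increments between distinct points are nondegenerate, has a unique maximizer \cite[Lemma 2.6]{KP}. The last assertion follows by exchanging the pieces between two common points.

Suppose that $t_{i-1}=t_i=\tau$. If $\tau$ is an endpoint of the path, then the increments from $\tau$ of some $W_i-W_l$ keep one sign on one side of this fixed time. This has probability zero. Otherwise, let $l<i<l'$ be the nearest lines with intervals of positive length. Then $\tau$ is a local maximum of $W_l-W_{l'}$, and
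\[
W_i(\tau+h)-W_i(\tau)\le W_{l'}(\tau+h)-W_{l'}(\tau)\qquad\text{for all small }h>0.
\]
Condition on $W_l$ and $W_{l'}$. There are countably many candidates $\tau$. By \cite{Dav}, almost surely $\sup_\tau\liminf_{h\downarrow0}h^{-1/2}(B_{l'}(\tau+h)-B_{l'}(\tau))=1$. So the right side is at most $C\sqrt h$ along a sequence $h\downarrow0$. By Blumenthal's law, the independent motion $W_i$ violates the inequality along this sequence.
\end{proof}

\begin{proposition}\label{prop:ibp}
Fix $n\ge1$ and $0\le s<t$. Let $Y(u)=e^{-u/2}G(e^us,0;e^ut,n)$, with geodesic $\gamma_u$.
\begin{enumerate}[label=(\roman*)]
\item Let $s=0$ and $t=1$. For $u\ne u'$, let $i^*$ be the last line on which $\gamma_u$ and $\gamma_{u'}$ meet, and $t^*$ their last common point on it. Put $\kappa(u,u')=\sigma_{i^*}^2t^*e^{-(u+u')/2}$. If $\Phi=\varphi(Y(u_1),\dots,Y(u_d))$, where $\varphi$ is $C^1$ with bounded gradient, then
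\begin{equation}\label{eq:ibp}
\EE\big[\Phi\,(Y(b)-Y(a))\big]=\frac12\sum_{j=1}^d\int_a^b\sgn(u_j-u)\,\EE\big[\partial_j\varphi\;\kappa(u,u_j)\big]\,du .
\end{equation}
\item For all $s<t$ and $b>0$, $\Var(Y(b)-Y(0))\le Ct\int_0^b\PP(\gamma_0\text{ and }\gamma_u\text{ meet})\,du$.
\end{enumerate}
\end{proposition}

\begin{proof}
The measures $\xi_i(dv)=e^{-v/2}dB_i(e^v)$ are independent white noises on $\RR$. A path with intervals $I_i$ contributes $\sum_i\sigma_i\langle\xi_i,g_i\rangle$ to $Y(u)$, where $g_i(v)=e^{(v-u)/2}\mathbf 1\{e^v\in I_i\}$. Thus $Y(u)$ is $Y(0)$ evaluated on the noise shifted by $u$. The term $A\sqrt t$ respects this symmetry.

Let $\phi_\eps$ be an even, smooth, compactly supported approximate identity. Define $Y_\eps$ by replacing $g_i$ with $\phi_\eps*g_i$. This replaces $B_i(t)$ by $\int\phi_\eps(v)e^{-v/2}B_i(e^vt)\,dv$. Hence $Y_\eps(u)\to Y(u)$ in $L^2$. The mollified geodesics are unique by \cite{KP}, and they converge almost surely to $\gamma_u$. The Malliavin derivative of $Y_\eps(u)$ is $(\sigma_i\,\phi_\eps*g_{i,u})_i$, where $g_{i,u}$ belongs to the mollified geodesic.

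Define $\Phi_\eps$ from $Y_\eps$. Expand $\Phi_\eps$ and $Y_\eps(0)$ in Wiener chaos, with kernels $p_m$ and $q_m$. Then $\EE[\Phi_\eps Y_\eps(u)]=\sum_m m!\langle p_m,q_m(\cdot-u)\rangle$. Since $DY_\eps(0)\in L^2(\Omega;H^1)$, we may differentiate term by term. By symmetry of the kernels,
\begin{equation}\label{eq:chaos}
\frac d{du}\EE[\Phi_\eps Y_\eps(u)]=-\EE\langle D\Phi_\eps,\partial_vDY_\eps(u)\rangle=\sum_j\EE\Big[\partial_j\varphi\sum_i\sigma_i^2\,\omega_\eps(g_{i,u_j},g_{i,u})\Big],
\end{equation}
where $\omega_\eps(g',g)=-\langle\phi_\eps*g',\partial_v\phi_\eps*g\rangle$. This form is antisymmetric, and it is bounded by $\sup|g'|$ times the total variation of $g$. Each $\omega_\eps$ in \eqref{eq:chaos} is therefore at most $2t$ in absolute value.

If the two mollified geodesics occupy the same interval on line $i$, then $g_{i,u_j}$ and $g_{i,u}$ are proportional, so the term vanishes \emph{whatever the value of $\sigma_i$}. If the limiting geodesics do not meet on line $i$, the term vanishes for small $\eps$.

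For (i), let $u<u_j$. By Lemma~\ref{lem:geo}, the limiting intervals on line $i^*$ have the same left endpoint, positive lengths, and different right endpoints. For small $\eps$ the mollified geodesics therefore meet on line $i^*$. So they agree on all earlier lines, and have the same left endpoint on line $i^*$. Only this line contributes. There, $g_{i^*,u_j}$ is a multiple of $g_{i^*,u}$ plus a function whose support begins where that of $g_{i^*,u}$ ends. At this point the latter two functions have jumps of asymptotic sizes $\sqrt{t^*}e^{-u_j/2}$ and $-\sqrt{t^*}e^{-u/2}$. As $\phi_\eps*\phi_\eps$ is even, $\omega_\eps\to\frac12t^*e^{-(u+u_j)/2}$. Antisymmetry handles $u>u_j$. Integrating \eqref{eq:chaos} and using dominated convergence gives \eqref{eq:ibp}.

For (ii), the same argument shows that only the first and last lines on which the geodesics meet can contribute. Take $\Phi=Y(0)$, and note that $\Var(Y(b)-Y(0))=-2\EE[Y(0)(Y(b)-Y(0))]$ by stationarity.
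\end{proof}

\begin{corollary}\label{cor:diff}
The process $(s,t)\mapsto G(s,m;t,n)-\EE G(s,m;t,n)$ has diffusive increments, with constants independent of $m$ and $n$.
\end{corollary}

\begin{proof}
In the setting of (i), let $Z=Y(\log t')-Y(\log t)$ with $t<t'$. Since $0\le\kappa\le\max\sigma_i^2$, \eqref{eq:ibp} and truncation give $\EE[Ze^{\lambda Z}]=\lambda\EE[\tau e^{\lambda Z}]$ for a random variable $0\le\tau\le C\log(t'/t)$. Hence $\EE e^{\lambda Z}\le\exp(C\lambda^2\log(t'/t))$. The centered increment of $G(0,0;\cdot,n)$ equals
\[
\sqrt t\,Z+(\sqrt{t'}-\sqrt t)\,(Y(\log t')-a_n).
\]
The last factor is sub-Gaussian uniformly in $n$, by Gaussian concentration. This handles the variable $t$. Rotating the plane by $180$ degrees gives the model with the period reversed, and handles $s$.
\end{proof}

\section{Fluctuation estimates and tightness}\label{sec:fluct}

\subsection{Upper bounds}

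Let $Z$ be continuous with diffusive increments on a convex subset of $\RR$ or $\RR^2$, with $Z(0)=0$. Chaining gives $\PP(\sup_{|z|\le r}|Z|>v\sqrt r)\le Ce^{-cv^2}$. Fix $\alpha>0$ and let $\psi_l(z)=\min(|z|^2/l,|z|)$. Summing over the shells $|z|\asymp2^jl^{2/3}$ gives, for $l,v\ge1$,
\begin{gather}
\PP\big(\sup(Z-\alpha\psi_l)>vl^{1/3}\big)\le Ce^{-cv},\label{eq:shell}\\
\PP\big(Z(z)\ge\alpha|z|^2/l\text{ for some }|z|\ge vl^{2/3}\big)\le Ce^{-cv^3}.\label{eq:shell2}
\end{gather}

\begin{proof}[Proof of \eqref{eq:tails}]
Write $n=n_1+n_2$ with $|n_1-n_2|\le1$. Then $G_n$ is the maximum over $z$ of $G(0,0;z,n_1)+G(z,n_1;n,n)$. The mean of this sum is $a_{n_1}\sqrt z+a_{n_2}\sqrt{n-z}$. It has second derivative at most $-c/n$, and is largest at $z^*=na_{n_1}^2/(a_{n_1}^2+a_{n_2}^2)$. The centered sum has diffusive increments.

With $2n$ in place of $n$, \eqref{eq:shell} gives $\EE G_{2n}\le2\EE G_n+Cn^{1/3}$. Iterating along $2^jn$, we obtain
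\begin{equation}\label{eq:mean}
2n-Cn^{1/3}\le\EE G_n\le2n .
\end{equation}
Hence $|z^*-n_1|\le Cn^{1/3}$, and \eqref{eq:shell2} gives $\PP(|\gamma(n_1)-n_1|>vn^{2/3})\le Ce^{-cv^3}$.

Now bisect $\{0,\dots,n\}$ repeatedly, and put $d_j=vn^{2/3}\sum_{i<j}2^{-i/3}$. Suppose that $\gamma(l)\le l+d_j$ at all levels of generation $j$. Between consecutive such levels $l,l'$, the path $\gamma$ lies weakly to the left of the geodesic from $(l+d_j,l)$ to $(l'+d_j,l')$. By the midpoint bound, the corresponding inequalities at generation $j+1$ then fail with probability at most $C2^j\exp(-cv^32^j)$. Summing over $j$, and arguing likewise on the left, proves the second bound.

Let $\hat G_n$ be the maximum over paths that stay within $vn^{2/3}$ of the diagonal. Let $G_n',\hat G_n'$ be the translates of $G_n,\hat G_n$ by $4vn^{2/3}$ along the lines. Then $\hat G_n$ and $\hat G_n'$ are independent, and they equal $G_n$ and $G_n'$ outside an event of probability $Ce^{-cv^3}$. By Corollary~\ref{cor:diff}, $\PP(|G_n-G_n'|>v^2n^{1/3})\le Ce^{-cv^3}$. So $G_n$ is within $v^2n^{1/3}$ of its median, except with probability $Ce^{-cv^3}$. Together with \eqref{eq:mean}, this proves the first bound.
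\end{proof}

\subsection{Subsequential limits}

We now use scaled coordinates, in which $(x,s)$ stands for $(sN+2xN^{2/3},sN)$. We call $x$ space and $s$ time, and round times to $N^{-1}\ZZ$. Points on line $i$ are assigned level $\lceil i/k\rceil$. A \emph{slab} is a set $\RR\times[s,t]$. The weight $\wt(\pi)$ of a path is centered and scaled as in $\M_N$. The set of spatial coordinates occupied by $\pi$ has diameter $\osc(\pi)$ and distance $\dist(\pi)$ from $0$. We say that $\pi$ stays in, meets or avoids an interval if this set does.

\begin{proposition}\label{prop:tight}
\begin{enumerate}[label=(\roman*)]
\item The sequence $\M_N$ is tight. The set $\mathfrak M$ of its limit laws is closed under the rescaling $\M\mapsto r^{-1/3}\M(r^{2/3}x,rs;r^{2/3}y,rt)$.
\item Fix a slab of duration $r$, and $v\ge C$. For large $N$, with probability at least $1-e^{-cv}$, every path in the slab satisfies
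\begin{equation}\label{eq:path}
\wt(\pi)\le vr^{1/3}+\dist(\pi)^{1/2}-c\sqrt v\,r^{-1/3}\osc(\pi).
\end{equation}
The constants do not depend on $r$ or $v$.
\item Every $\M\in\mathfrak M$ satisfies $\M(x,s;y,t)=\max_z\{\M(x,s;z,r)+\M(z,r;y,t)\}$ for $s<r<t$, and is independent over non-overlapping slabs. The field
\[
\mathcal R(x,s;y,t)=\M(x,s;y,t)+(x-y)^2/(t-s)
\]
is invariant in law under translations and under the shears $(x,s)\mapsto(x+\lambda s,s)$. For fixed $\alpha>0$, with probability at least $1-Ce^{-cv}$,
\begin{equation}\label{eq:twosided}
|\mathcal R(x,s;y,t)|\le\alpha\max(v,|x|,|y|)\quad\text{for all }x,y\text{ and }s,t\in[-2,2]\text{ with }t-s\ge\tfrac12 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We show that, on a compact set, increments of $\M_N$ over distance $\eps$ have exponential tails on the scale $\eps^{1/3}$. Tightness then follows from Kolmogorov's criterion and \eqref{eq:tails}. For spatial increments, use Corollary~\ref{cor:diff} and \eqref{eq:mean}. For a time increment of $l$ levels, write in unscaled terms
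\begin{multline*}
G(p;t+l,n+l)-G(p;t,n)-2l\\
=\max_z\big\{[G(p;t+z,n)-G(p;t,n)-z]+[G(t+z,n;t+l,n+l)-2l+z]\big\}.
\end{multline*}
By concavity, the first bracket has mean at most $C|z|N^{-1/3}$. The second has mean at most $-(\sqrt l-\sqrt{l-z})^2$. The sum of the means is at most $Cl^{1/3}-c\psi_l(z)$. Now \eqref{eq:shell} and \eqref{eq:tails} give the upper tail, and $z=0$ gives the lower tail. The starting point is treated in the same way. Rescaling by $r$ amounts to replacing $N$ by $rN$.

(ii) By rescaling, take $r=1$. Consider a block of $l$ levels, and put $\Psi=(\sqrt{t-s}-\sqrt l)^2$ in unscaled terms. By \eqref{eq:tails} and \eqref{eq:shell}, the supremum of
\[
G(s,m;t,m+l)-(t-s)-l+\Psi/2,
\]
over all $t$ and over $s$ in a cell of length $l^{2/3}$, has an exponential upper tail on the scale $l^{1/3}$. Bisect the slab repeatedly. In a block of generation $j$, allow the $i$th cell from the origin the amount $l^{1/3}(v2^{j/6}+|i|^{1/4})$. By a union bound, with probability $1-Ce^{-cv}$, every path crossing such a block from $x$ to $y$ has scaled weight at most
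\[
C2^{-j/6}(v+|x|^{1/4})-\tfrac12N^{-1/3}\Psi .
\]
For large $N$ we have $N^{-1/3}\Psi\ge\sqrt v\,|y-x|-Cvl/N$. Cut $\pi$ at its leftmost and rightmost points, and cut each part into at most two blocks of each generation. Summing the bounds, and adjusting $v$ by a constant factor, gives \eqref{eq:path}.

(iii) By (ii), maximizers are tight, so the composition law passes to the limit. Independence and translation invariance are inherited. Shear invariance is the limit of Brownian scaling by the factor $1+2\lambda N^{-1/3}$. By the proof of (i), the supremum of $|\mathcal R|$ over a fixed compact set has an exponential tail. Restrict $x$ and $y$ in \eqref{eq:twosided} to unit intervals at distance $\theta$. The resulting set is covered by $C(1+\theta)^2$ sheared translates of a fixed compact set. A union bound finishes the proof.
\end{proof}

We will use three consequences of \eqref{eq:path} without further comment. First, variational problems with continuous boundary data, bounded above by $K(1+|x|)$, converge along with $\M_N$, and their maximizers are tight. Second, \eqref{eq:path} and a lower bound on a passage time confine its geodesics to a bounded interval. Third, geodesics with endpoints in a compact subset of $\{s<t\}$ are asymptotically equicontinuous. For this last point, apply \eqref{eq:path} with $v=r^{-1/3}$ to $O(1/r)$ slabs of small duration $r$.

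\subsection{The lower bound}

\begin{lemma}\label{lem:nondeg}
For no $\M\in\mathfrak M$ is $\M(0,0;0,1)$ deterministic.
\end{lemma}

With \eqref{eq:tails}, this gives $\Var G_n\ge cn^{2/3}$ and completes the proof of Theorem~\ref{thm:exp}.

\begin{proof}
Otherwise, by Proposition~\ref{prop:tight}(iii), $\M(x,0;y,1)+(x-y)^2$ is a constant. Apply Proposition~\ref{prop:ibp}(i) with $n=N$ and $A=2\sqrt N$. The passage time to $t=2N+2yN^{2/3}$ is now
\[
\max_s\big\{W_1(s)+2\sqrt{Ns}+G(s,0;t,N)\big\}.
\]
The maximizer is the exit time from line $1$, and by \eqref{eq:shell2} it is $N+O(N^{2/3})$. Along the subsequence we therefore have
\[
\sqrt2N^{1/6}\big(Y(\log t)-Y(\log2N)\big)\Rightarrow H(y)-H(0),\qquad H(y)=\max_x\{\sqrt2\,W_1(x)-2(x-y/2)^2\}.
\]
Second moments converge too, by the sub-Gaussian bound in the proof of Corollary~\ref{cor:diff}. Since $t^*$ is at least the smaller exit time, $\kappa\ge\frac13\min\sigma_i^2$ with high probability. Thus \eqref{eq:ibp} gives $\EE(H(y)-H(0))^2\ge cy$ for $y>0$. But $H$ is Lipschitz on $[0,1]$ with a square-integrable constant. This is a contradiction for small $y$.
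\end{proof}

\section{Coalescence of geodesics}\label{sec:coal}

A maximum of weights over any family of paths is a convex function of the noise, and is increasing in the increments of the $B_i$. So upper bounds on weights define convex, decreasing events. We use three standard inequalities.

By the Harris inequality \cite{Bb}, decreasing events are positively correlated. By Ehrhard's inequality \cite{Ehr}, the Gaussian quantile of $\PP(V\le v)$ is concave in $v$ when $V$ is convex. By Pr\'ekopa's theorem \cite{Pre}, $F(v)=\PP(\{V\le v\}\cap U)$ is log-concave when $V$ and $U$ are convex. Comparing slopes of $\log F$, we get for $0<m\le1\le v'-v$ that
\begin{equation}\label{eq:logc}
F(v)\ge\tfrac12,\quad F(v')-F(v)\ge q\qquad\Longrightarrow\qquad F(v)-F(v-m)\ge\frac{cqm}{v'-v}.
\end{equation}

The first lemma creates a localized peak in a thin slab. The \emph{core} of an interval is the concentric interval of half the length.

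\begin{lemma}\label{lem:spike}
Fix $K\ge1$ and an interval $J$ with center $y$. Consider paths from $(z,0)$ to $(z',\eta)$. Let $Y$ be the largest weight of a path that has $z=z'=y$ and stays in the core. Let $U$ be the event that every path meeting the core has weight at most $1/\eta$, and weight at most $-K(1+|z-y|+|z'-y|)$ if it does not stay in $J$. For small $\eta$ and large $N$,
\[
\PP(Y\ge K)\ge\exp(-CK^2\eta^{-2/3}),\qquad \PP(U^c)\le e^{-c/\eta}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tails}, $Y$ equals the unrestricted passage time with probability tending to one as $\eta\to0$. By Theorem~\ref{thm:exp}, the distribution function of $\eta^{-1/3}Y$ therefore takes values in $[c,1-c]$ at two points of $[-C,C]$ that are at least $c$ apart. By Ehrhard's inequality, its Gaussian quantile has slope at most $C$ beyond these points. This is the first bound.

For the second, center \eqref{eq:path} at $y$ and take $v=1/\eta$. A path meeting the core then has weight at most $2\eta^{-2/3}-c\eta^{-5/6}\osc(\pi)$. If it leaves $J$, then $\osc(\pi)\ge|J|/4$.
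\end{proof}

\begin{proposition}\label{prop:coal}
For $K,\eps>0$ there is $d>0$ such that the following has probability at least $1-\eps$ for large $N$. All geodesics from $[-K,K]\times\{0\}$ to $[-d,d]\times\{1\}$ pass through a common point, whose time lies in $[1-\eps,1-d]$.
\end{proposition}

\begin{proof}
\emph{Step 1: meeting with positive probability.} Apply Proposition~\ref{prop:ibp}(ii) with $n=s=N$, $t=2N$ and $b=xN^{-1/3}$. For a large fixed $x$, the two geodesics stay in disjoint tubes with high probability. So $\Var(Y(b)-Y(0))\ge cN^{2/3}$ by Theorem~\ref{thm:exp}. By planarity, the meeting probability decreases in $u$. It is thus bounded below at $u=x'N^{-1/3}$ for some fixed $x'>0$. By planarity and rescaling, there are $d_0,c_0>0$ with the following property. In a given slab of duration between $\frac12$ and $1$, all crossing geodesics with both ends in $J=[-d_0,d_0]$ share a point, with probability at least $c_0$.

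\emph{Step 2: a funnel.} Fix $K_1$ and $T\in[\frac34,1]$. We construct an event in the slab $[0,T]$, of probability at least $c(K_1)>0$, with the following effect. For every $h$ with $h(z)-h(0)\le K_1(1+|z|)$, all optimal paths from the initial condition $h$ to $J\times\{T\}$ pass through one point, which does not depend on $h$.

On $[\eta,T]$, require the event of Step 1 and
\[
\M_N(z',\eta;y,T)\le\M_N(0,\eta;y,T)+K_2-(K_1+1)|z'|\qquad(z'\in\RR,\ y\in J).
\]
For large $K_2$ this has probability at least $c_0/2$, uniformly in $\eta\le\frac14$. On $[0,\eta]$, require $\{Y\ge K_3\}\cap U$ from Lemma~\ref{lem:spike}, with $K_3=K_1+K_2+2$. Require also that paths avoiding the core have weight at most $1+|z'|-K_1|z-z'|$. This last event is independent of $Y$, and is likely by \eqref{eq:path}. Since $e^{-c/\eta}\ll\exp(-C\eta^{-2/3})$, all requirements hold with probability bounded below, for a small fixed $\eta$.

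Take $h(0)=0$. At time $\eta$ the evolved profile is at least $K_3$ at $0$, and at most $(K_1+1)(1+|z'|)$ outside $J$. So optimal paths are in $J$ at time $\eta$, and they pass through the common point of Step 1.

\emph{Step 3: many trials.} By planarity, it suffices to make the geodesics $\gamma^\pm$ from $(\pm K,0)$ to $(\pm d,1)$ meet. Call $r\le\frac12$ regular if both profiles $\M_N(\pm K,0;\cdot,1-r)$, rescaled by $r$, satisfy the bound on $h$ in Step 2. By Corollary~\ref{cor:diff} and concavity of the mean, we can choose $K_1$ so that each fixed $r$ is regular with probability at least $1-\eps/8$. Choose $M$ with $(1-c(K_1))^{M/2}\le\eps/4$.

By equicontinuity, choose $\eps>r_1>\dots>r_{M+1}>d$, with $r_{i+1}\le r_i/4$, such that $|\gamma^\pm(1-r_{i+1})|\le d_0r_i^{2/3}$ for all $i\le M$, with probability at least $1-\eps/4$. With probability at least $1-\eps/4$, half of $r_1,\dots,r_M$ are regular. The funnel event in $[1-r_i,1-r_{i+1}]$ is independent of everything before time $1-r_i$. Hence, outside total probability $\eps$, it occurs for a regular $r_i$, and $\gamma^\pm$ meet in that slab.
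\end{proof}

\section{Decoupling of the branch line}\label{sec:dec}

A \emph{fork} consists of a source $p$ and two targets $q_1,q_2$ at a common later time, with $q_1$ to the left of $q_2$. We allow these points to depend on $N$, provided that they converge to a fork. The \emph{mark} of the fork is $\varsigma_N=\sigma_{i^*}^2$, where $i^*$ is the last line on which its two geodesics meet. This section proves the following result.

\begin{proposition}\label{prop:dec}
Suppose that $\M_N\Rightarrow\M$ and $\chi_N\to\chi$ along a subsequence. Along that subsequence, $\EE[(\varsigma_N-\chi)\Phi(\M_N)]\to0$ for every fork and every bounded continuous $\Phi$.
\end{proposition}

\subsection{Steering two geodesics}

By \emph{data} for a slab we mean continuous functions $h,f^1,f^2$ that vanish at $0$, with $D=f^2-f^1$ nondecreasing. The \emph{$j$-value} of a path crossing the slab from $z$ to $z'$ is $h(z)+\wt(\pi)+f^j(z')$. Let $\Gamma_j$ be the largest $j$-value, and $\Gamma=\max(\Gamma_1,\Gamma_2)$. These quantities are defined for $\M\in\mathfrak M$ as well, with $\M$ in place of $\wt$.

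To separate the two optimal paths we must produce a tie, to within the increase of $D$. It is essential that the cost of doing so is only linear in this increase.

\begin{lemma}\label{lem:steer}
Fix $K\ge1$ and $0<4d'\le d\le\frac12$. Let $J_1,J_2$ be the intervals of radius $d'$ around $-d$ and $d$. There are $\eta\in(0,\frac14)$ and $c_0>0$ with the following property. Let $\M\in\mathfrak M$, and take data for $[0,\eta]$ that are at most $K(1+|z|)$ everywhere and at least $-K$ on $[-1,1]$. Let $A$ be the event that, for $j=1,2$, every maximizer for $\Gamma_j$ starts in the interior of $J_j$. Then
\[
\PP(A)\ge c_0\,m\,\PP(\Gamma<K),\qquad m=\min\{1,\,D(d/2)-D(-d/2)\}.
\]
\end{lemma}

\begin{proof}
We work with large $N$, and assume $m>0$. Let $V_j$ be the largest $1$-value of a path that stays in $J_j$. Apply Lemma~\ref{lem:spike} to $J_1$ and $J_2$ with constant $12K$. Let $U$ be the intersection of the two events it provides, and let $p=\exp(-C\eta^{-2/3})$ be its lower bound. On $U$ we have $V_j\le2/\eta$ as soon as paths avoiding the cores have value at most $K$.

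Let $\F_0$ be generated by the noise outside both cores, and $\F_1$ by the noise outside the right core. Let $O'\in\F_0$ be the event that all paths avoiding both cores have both values below $K$. It is decreasing and contains $\{\Gamma<K\}$. By the Harris inequality, conditioning on $O'$ does not increase the probability of $U^c$ or of $\{V_j>6K\}$. For small $\eta$, \eqref{eq:path} and Markov's inequality give an $\F_0$-measurable $\Omega_0\subset O'$, with $\PP(\Omega_0)\ge\frac12\PP(O')$, on which
\[
\PP(V_j\le6K\mid\F_0)\ge\tfrac34,\qquad\PP(V_j\ge10K\mid\F_0)\ge p,\qquad\PP(U^c\mid\F_0)\le p^3 .
\]
The middle bound holds because the variable $Y$ of Lemma~\ref{lem:spike} depends only on the core. Given $\F_0$, the variables $V_1$ and $V_2$ are independent.

Work on $\Omega_0$. By \eqref{eq:logc}, $V_1\in(8K-1,8K]$ with conditional probability at least $cp\eta$. As $p\ll\eta$, this remains true, with a smaller $c$, if we also require $\PP(U^c\mid\F_1)\le p/4$. Now condition on $\F_1$, which fixes $V_1$, and apply \eqref{eq:logc} to $V_2$ and the convex event $U$. We obtain
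\[
\PP\big(O'\cap U\cap\{V_1\ge7K,\ V_1-\tfrac23m<V_2\le V_1-\tfrac13m\}\big)\ge c(p\eta)^2m\,\PP(O').
\]

On this event, a path that stays in neither $J_1$ nor $J_2$ has both values at most $K$. For target $1$, the interval $J_1$ beats $J_2$ by at least $m/3$. For target $2$, the best value in $J_2$ is at least $V_2+D(d/2)\ge6K$, and the best value in $J_1$ is at most $V_1+D(-d/2)$. So $J_2$ wins by at least $m/3$. In both cases $\Gamma_j$ exceeds the $j$-value of every path starting outside $J_j$ by at least $m/3$. This is a closed condition, and $\{\Gamma<K\}$ is open, so the bound passes to the limit.
\end{proof}

The event $\{\Gamma<K\}$ may be very unlikely, because of distant competitors. The next lemma shows that conditioning on it has little local effect. We call data \emph{$K$-regular} if each of the three functions $g$ satisfies
\[
-K(1+z^2)\le g(z)\le K(1+|z|)\qquad(z\in\RR).
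\]

\begin{lemma}\label{lem:cond}
Fix $K,L,\delta>0$. Let $K'$ be large and then $N$ large. For $K$-regular data on the slab $[-2,2]$, let $O=\{\Gamma<K'\}$. Then $\PP(E\cap O)\le(1+\delta)\PP(E)\PP(O)$ for every event $E$ that is increasing, or is determined by the noise in $[-L,L]\times[-2,2]$.
\end{lemma}

\begin{proof}
The first case is the Harris inequality. For the second, write $O=O'\cap U$, where $O'$ concerns the paths avoiding $[-L,L]$ and $U$ the others. By \eqref{eq:path}, $\PP(U)\ge1/(1+\delta)$ for large $K'$. Now $\PP(E\cap O)\le\PP(E)\PP(O')$ by independence, and $\PP(O')\PP(U)\le\PP(O)$ by the Harris inequality.
\end{proof}

\subsection{Comparison with a local fork}

Fix a fork. Passing to a further subsequence, assume that $(\M_N,\varsigma_N)\Rightarrow(\M,\varsigma)$, and put $w=\EE[\varsigma\mid\M]$. Let $\rho$ be the reciprocal of a large integer, chosen in the proof of Lemma~\ref{lem:many}.

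A \emph{box} $B$ of generation $n$ is a point $(x,s)\in\rho^{2n}\ZZ\times\rho^{3n}\ZZ$, together with the slab of times $[s-2\rho^{3n},s+2\rho^{3n}]$. We require this slab to lie strictly between the times of the fork. The \emph{coordinates of $B$} are centered at $(x,s)$ and rescaled by $\rho^{3n}$, so that the slab becomes $[-2,2]$ and weights are measured in units of $\rho^n$.

The data of $B$ are the passage times from $p$ to the bottom of the slab, and from its top to $q_1$ and $q_2$, each minus its value at $0$. The function $D$ is nondecreasing by planarity. The data are measurable with respect to the $\sigma$-field $\F_B$ generated by $\M$ before and after the slab. Given $K$ and $K'$, let
\[
O_B=\{\Gamma<K'\},\qquad \mu_B=\big(D(K)-D(-K)\big)\,\mathbf 1\{\text{the data are $K$-regular}\}\,\mathbf 1_{O_B},\qquad Z_n=\sum_B\mu_B ,
\]
where the sum is over generation $n$.

We always take $K'$ outside the countable set of atoms of the variables $\Gamma$. Bounds from Lemma~\ref{lem:cond}, applied with the data frozen, then pass to the limit as bounds conditional on $\F_B$ and $O_B$.

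\begin{lemma}\label{lem:compare}
Fix $K\ge1$, a small $\delta>0$, and a sufficiently large $K'$. There are $c_1>0$ and numbers $\bar\varsigma_n$, not depending on the fork, such that $\EE Z_n\le1/c_1$ and
\begin{equation}\label{eq:compare}
c_1\,\EE\sum_B\mu_B\big(|\tilde w_B-\bar\varsigma_n|-C\delta\big)^+\le\EE\sup_B|w-\tilde w_B|
\end{equation}
for all $\F_B$-measurable variables $\tilde w_B\in[0,\max\sigma_i^2]$. Here $C$ depends only on $(\sigma_i)$.
\end{lemma}

\begin{proof}
Use the coordinates of $B$. We split its slab into a main part $[-2,2-\eta]$ and a thin part $[2-\eta,2]$. All choices made before that of $\eta$ are uniform in $\eta\le\frac14$.

\emph{The main part.} Let $T_B$ be the event that
\[
\M(z,-2;z',2-\eta)\le K_1+|z'|^{1/2}-(K+1)|z-z'|\quad\text{for all }z,z',
\]
and that $\M(0,-2;z',2-\eta)\ge-K_1$ for $|z'|\le K+2$. We take $K_1$ so large that $T_B$ fails with probability at most $\delta^2$, also for large finite $N$. Suppose that $T_B$ holds and the data are regular. Then the profile evolved from $h$ to time $2-\eta$ has a linear upper bound. On $[-K-2,K+2]$ it is bounded below, and its maximizers lie in $[-L+1,L-1]$ for some $L=L(K,K_1)$.

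For $y\in d\ZZ$ with $|y|\le K+1$, consider the \emph{local fork} with source $(y,-2)$ and targets $(y\mp d,2-\eta)$. Its \emph{gates} are the intervals of radius $d'$ around the targets. Let $C_B$ be the event that any two geodesics from $[-L,L]\times\{-2\}$, one to each gate, meet, and that their last meeting line is that of the local fork.

We claim that $\PP(C_B)\ge1-\delta^2$ for large $N$, if $d$ and then $d'$ are small. By Proposition~\ref{prop:coal}, for small $d$ all these geodesics share a point. By equicontinuity, geodesics to different gates do not meet during a short final time interval. By Proposition~\ref{prop:coal} again, for small $d'$ all geodesics to one gate share a point in that interval. Between the two common points they coincide with a geodesic of the local fork, by uniqueness. This proves the claim.

Choose $y$, as a function of the data, to maximize $D(y+d/2)-D(y-d/2)$. This increment is at least a constant times $D(K)-D(-K)$. Let $\varsigma_B$ be the mark of this local fork. Pass to a subsequence along which the countably many local marks and indicators converge jointly with $\M_N$ and $\varsigma_N$, and keep the same names for their limits. By translation invariance, the mean $\bar\varsigma_n$ of a local mark depends only on $n$.

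Next we condition on $O_B$. Choose $L'$ so large that \eqref{eq:path}, together with lower bounds on passage times restricted to $[-L',L']$, confines all the geodesics above to $[-L',L']$, outside probability $\delta^2$. The failure of \eqref{eq:path}, or of the upper bound in $T_B$, is an increasing event. The restricted passage times, and the versions of $C_B$ and $\varsigma_B$ defined from them, depend only on the noise in $[-L',L']$. So Lemma~\ref{lem:cond} shows, for large $K'$ and regular data, that
\begin{equation}\label{eq:condbd}
\PP(T_B^c\cup C_B^c\mid\F_B,O_B)\le C\delta^2,\qquad\big|\EE[\varsigma_B\mid\F_B,O_B]-\bar\varsigma_n\big|\le C\delta .
\end{equation}

\emph{The thin part.} Apply Lemma~\ref{lem:steer}, centered at $y$, to the evolved profile and $f^1,f^2$. We use a constant so large that its hypotheses hold on $T_B$, and that its event $\{\Gamma<K\}$ contains $O_B$. This fixes $\eta$. Let $A_B$ be the intersection of the resulting event $A$ with $T_B$ and with regularity of the data. Since $\mu_B$ is bounded, we get
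\begin{equation}\label{eq:plant}
\EE[\mathbf 1_{A_B}X]\ge c\,\EE[\mu_B\mathbf 1_{T_B}X]
\end{equation}
for every $X\ge0$ determined by $\M$ outside the thin part.

On $A_B\cap C_B$, in a Skorokhod representation and for large $N$, the geodesics of the original fork enter through $[-L,L]$, meet in the main part, and leave through different gates. They cannot meet again. Hence $\varsigma=\varsigma_B$. Moreover, $A_B\cap C_B$ occurs for at most $C(K)$ boxes of generation $n$. Indeed, the slab must contain the branch line, and the first geodesic must pass within distance $K+2$ of the center of $B$ at time $2-\eta$.

Let $w_B=\EE[\varsigma_B\mid\M]$ and $\Theta_B=\{\PP(C_B^c\mid\M)\le\delta\}$. By independence of slabs and the composition law, both are determined by $y$ and by $\M$ in the main part. Conditioning the last two conclusions on $\M$ gives
\[
\sum_B\mathbf 1_{A_B\cap\Theta_B}\le2C(K),\qquad|w-w_B|\le C\delta\quad\text{on }A_B\cap\Theta_B .
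\]
By \eqref{eq:condbd} and Markov's inequality, $\PP(T_B\cap\Theta_B\mid\F_B,O_B)\ge1-C\delta$. Taking $X=\mathbf 1_{\Theta_B}$ in \eqref{eq:plant} and summing over $B$ bounds $\EE Z_n$.

Finally take $X=\mathbf 1_{\Theta_B}(|w_B-\tilde w_B|-C\delta)^+$. On $A_B$ we have $X\le\mathbf 1_{\Theta_B}|w-\tilde w_B|$. By \eqref{eq:condbd} and Jensen's inequality,
\[
\EE[\mathbf 1_{T_B}X\mid\F_B,O_B]\ge(|\tilde w_B-\bar\varsigma_n|-C\delta)^+ .
\]
Summing \eqref{eq:plant} over $B$ gives \eqref{eq:compare}.
\end{proof}

\subsection{Existence of regular boxes}

It remains to show that the weights $\mu_B$ do not vanish in total.

\begin{lemma}\label{lem:many}
For $\delta>0$, all large $K$, and then all large $K'$, we have $\liminf_n\PP(Z_n\ge\frac12)\ge1-\delta$.
\end{lemma}

\begin{proof}
\emph{Step 1: candidate points.} Say that the fork has times $0$ and $1$. Let $\gamma$ be a continuous geodesic of $\M$ from $p$ to $q_1$, obtained as a joint limit of the prelimiting ones. Set
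\[
\Delta(s)=\M(p;q_2)-\M(p;\gamma(s),s)-\M(\gamma(s),s;q_2).
\]
This function is continuous and tends to infinity as $s\to1$. By Proposition~\ref{prop:coal} for the rotated model, it vanishes near $0$. For $u\in(0,\rho^n]$, let $P_u$ be the first point of $\gamma$ at which $\Delta=u$. Then
\begin{equation}\label{eq:u}
\M(P_u;q_2)-\M(P_u;q_1)=\M(p;q_2)-\M(p;q_1)-u .
\end{equation}
Rounding the coordinates of $P_u$ downward gives a chain of boxes $B_i$, $i_*\le i\le n$. Outside an event of probability $\delta/2$, we can take $i_*$ deterministic and all the $P_u$ in a deterministic compact set.

\emph{Step 2: deterministic bounds along a chain.} For $i<n$, the slab of $B_i$ minus the slab of $B_{i+1}$ consists of two time intervals. For $i=n$, use instead all the intervals $[-2,s]$ and $[s,2]$ with $0\le s\le1$. In the coordinates of $B_i$, let $\beta_i$ be the least $v\ge1$ such that $|\mathcal R|\le\rho^2\max(v,|z|,|z'|)$ for all passages from $z$ to $z'$ across these intervals. For a deterministic chain the $\beta_i$ are independent, and by \eqref{eq:twosided} they have exponential tails.

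Let $\lambda_i\ge1$ be the least regularity constant of the data of $B_i$, and put $v_i=\lambda_i+\beta_i$. Let $g'$ be one of the three data functions, evolved toward the inside of the slab across one of these intervals. Comparison with $z=0$ shows that every maximizer for $g'(y)$ satisfies $|z|\le C(v_i+|y|)$. Using a maximizer for one point as a competitor for another, we obtain
\begin{gather*}
-C(v_i+y^2)\le g'(y)\le Cv_i(v_i+|y|),\\
|g'(y)-g'(y')|\le C(v_i+|y|+|y'|)(|y-y'|+\rho^2).
\end{gather*}
The constants here are absolute.

Let $o_i$ be the value of $\Gamma$ for $B_i$. Let $b_i$ be the largest distance from $0$ at which a geodesic from $P_u$ to $q_1$ or $q_2$ crosses the top of the slab of $B_i$. Take $y'\in[0,1]$ to be the center of $B_{i+1}$. The bounds above give
\[
\lambda_{i+1}\le1+C\rho v_i,\qquad o_i\le Cv_i^2+\rho\,o_{i+1},\qquad b_i\le Cv_i+C\rho^2b_{i+1}.
\]
For the linear upper bound in $\lambda_{i+1}$, we use the second line when $|y|\le v_i$ and the first line otherwise. Also $b_n\le Cv_n$, and $o_n\le Cv_n^2$ because $u\le\rho^n$. Fix $\rho$ so that $C\rho\le\frac18$.

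Call $i$ \emph{tame} if $\beta_l\le K_02^{|l-i|}$ for all $l\in[i_*,n]$. Let $i\ge n/2$ be tame, with $n$ so large that the finitely many possible values of $\lambda_{i_*}$ are at most $4^{n/2-i_*}$. The recursions give $v_l\le CK_02^{l-i}$ for $l\ge i$. Hence
\[
\lambda_i\le CK_0,\qquad b_i\le CK_0,\qquad o_i\le CK_0^2 .
\]
The left side of \eqref{eq:u} lies between the values of $\M(\cdot;q_2)-\M(\cdot;q_1)$ at the two crossing points that define $b_i$. Thus, if $K\ge CK_0$ and $K'>CK_0^2$,
\begin{equation}\label{eq:leb}
\mathrm{Leb}\{u:\ B_i=B\text{ and $i$ is tame}\}\le\rho^i\mu_B .
\end{equation}

\emph{Step 3: some generation near $n$ is tame.} Let $e_l=\lceil\log_2(\beta_l/K_0)\rceil^+$. The index $l$ prevents $i$ from being tame exactly when $|l-i|<e_l$. For $e\ge1$ we have $\PP(e_l\ge e)\le\theta^e$, where $\theta\to0$ as $K_0\to\infty$. If no $i\ge n/2$ is tame, then $\sum e_l\ge n/4$. There are $O(\rho^{-5n})$ chains, so for large $K_0$ this happens for some chain with probability tending to zero.

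Suppose that the last tame index is $i=n-j\ge n/2$, with $j\ge1$. Then $e_l\le|l-i|$ for all $l$, so only indices $l>i$ can affect later generations. Therefore
\begin{equation}\label{eq:cover}
\sum_{l>i}e_l\ge j/2,\qquad e_l\le l-i\quad(l>i).
\end{equation}
We bound the probability of \eqref{eq:cover} for a fixed chain below a box $B$ of generation $i$, given $\F_B$ and $O_B$. Here $K=CK_0$, the data are regular, and $K'$ is large. Define $e_l^+$ and $e_l^-$ like $e_l$, using only upward or only downward deviations of $\mathcal R$. One of their two sums is at least $j/4$.

The events $\{e_l^+\ge e\}$ are increasing. Suppose instead that $e_l^-=e\ge1$, and put $v=K_02^e$. Then $\mathcal R<-\rho^2v/2$ for some $|z|,|z'|\le v$. For finite $N$, this implies the same event for paths restricted to $[-Cv,Cv]$. By \eqref{eq:twosided}, and \eqref{eq:path} with parameter $v^2$, the restricted event has probability at most $Ce^{-cv}$ for large $N$. Since $e\le l-i$, it depends only on the noise within distance $CK_0$ of the center of $B$, in the coordinates of $B$.

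Lemma~\ref{lem:cond} thus applies to either sign. After enlarging $\theta$, prescribed values of $(e_l^+)_{l>i}$, or of $(e_l^-)_{l>i}$, with sum $S$ have conditional probability at most $2\theta^S$. Summing over these values, \eqref{eq:cover} has conditional probability at most
\[
4\theta^{j/8}(1-\sqrt\theta)^{-j}\le\rho^{7j},
\]
once $K_0$ is fixed large enough.

There are $\rho^{-5j}$ chains below $B$. By \eqref{eq:leb} and Lemma~\ref{lem:compare}, the expected fraction of $u\in(0,\rho^n]$ whose last tame index is $n-j$ is at most
\[
\rho^{-j}\rho^{-5j}\rho^{7j}\,\EE Z_{n-j}\le C\rho^j .
\]
Choose $j_0$ with $\sum_{j>j_0}C\rho^j\le\delta/4$. With probability at least $1-\delta-o(1)$, half of the values of $u$ have a tame index in $[n-j_0,n]$. For these, $n$ itself is tame with $K_02^{j_0}$ in place of $K_0$. Applying \eqref{eq:leb} with $i=n$ and this larger constant gives $Z_n\ge\frac12$.
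\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
Fix $\delta$. Take $K,K'$ as in Lemmas~\ref{lem:compare} and~\ref{lem:many}, both for the given fork and for the fork that defines $\chi_N$. Choose a Lipschitz function $\tilde w\in[0,\max\sigma_i^2]$ of finitely many values of $\M$, with $\EE|w-\tilde w|\le\min(c_1,1)\delta$.

Define $\tilde w_B$ by deleting the slab of $B$. That is, in each of these passage times, join the part before the slab directly to the part after it. If the slab is within $\eps_n$ of an endpoint, move that endpoint inward by $2\eps_n$ in time instead. If $\eps_n\to0$ slowly, continuity of $\M$ and \eqref{eq:twosided} give $\sup_B|\tilde w_B-\tilde w|\to0$ in probability.

Now \eqref{eq:compare} and Lemma~\ref{lem:many} give $\EE|w-\bar\varsigma_n|\le C\delta$ for large $n$. The same holds for the second fork, with the same $\bar\varsigma_n$, and its mark has mean $\chi$. Hence $\EE|w-\chi|\le C\delta$ for every $\delta$. So $w=\chi$ for every joint subsequential limit, which is the assertion.
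\end{proof}

\section{Characterization and Convergence}\label{sec:char}

Fix a subsequence along which $\M_N\Rightarrow\M$ and $\chi_N\to\chi$. For a function $h$, write
\[
\mathcal K_rh(y)=\max_x\{h(x)+\M(x,0;y,r)\}.
\]

\subsection{Invariance of Brownian motion}

\begin{lemma}\label{lem:inv}
Let $h$ be a two-sided Brownian motion of variance $2\chi$, independent of $\M$. Then $\mathcal K_rh$ has the same increments in law as $h$. If $h$ is given drift $2\lambda$, then $\EE[\mathcal K_rh(0)-h(0)]=\lambda^2r$.
\end{lemma}

\begin{proof}
Let $\mathcal A_T(y)=\mathcal R(0,-T;y,0)$. Apply \eqref{eq:ibp} with $n=TN$ and $e^u=TN+2yN^{2/3}$. The increments of $\sqrt T N^{1/6}Y$ converge to those of $\mathcal A_T$, and they are uniformly sub-Gaussian. By Proposition~\ref{prop:coal} at scale $TN$, the factor $t^*e^{-(u+u')/2}$ in $\kappa$ tends to $1$ in probability as $N\to\infty$ and then $T\to\infty$. By Proposition~\ref{prop:dec}, we may replace the other factor by $\chi$.

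Thus, for $S=\sum_j\alpha_j(\mathcal A_T(y_j)-\mathcal A_T(y_{j-1}))$ with $y_0<y_1<\cdots$,
\[
\EE[Se^{i\xi S}]=2i\xi\chi\sum_j\alpha_j^2(y_j-y_{j-1})\,\EE e^{i\xi S}+o(1)\qquad(T\to\infty).
\]
With Corollary~\ref{cor:diff}, this shows that the increments of $\M(0,-T;\cdot,0)$ converge to those of $h$, with a tight linear upper bound. Applying $\mathcal K_r$ gives $\M(0,-T;\cdot,r)$, whose increments have the same limit. This proves invariance.

When $\lambda=0$, invariance makes $\EE[\mathcal K_rh(0)-h(0)]$ additive in $r$. By \eqref{eq:twosided} and rescaling it is $O(r^{1/3})$ for all $r$, so it vanishes. For general $\lambda$, complete the square and use the stationarity of $\mathcal R(\cdot,0;0,r)$.
\end{proof}

From now on, replace $\M$ by $\chi^{-2/3}\M(\chi^{1/3}x,s;\chi^{1/3}y,t)$. Then Lemma~\ref{lem:inv} holds with variance $2$, and Proposition~\ref{prop:tight}(iii) still holds. By \cite{DOV}, constant coefficients give $\M=\LL$. So everything we prove for $\M$ applies to $\LL$.

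Let $r$ be small and $\delta=r^{3/5}$. Call a quantity \emph{negligible} if it is $O(\exp(-r^{-c}))$ for some $c>0$.

\begin{lemma}\label{lem:burke}
Let $h$ be a Brownian motion of variance $2$, and $h'=\mathcal K_rh$. Let $[y_i,y_i']\subset[-1/r,1/r]$ be intervals, possibly points, at mutual distance at least $2\delta$. Consider the increments of $h'$ on each interval, the increments of $h$ outside $\bigcup_i(y_i-\delta,y_i'+\delta)$, and
\[
U_i=h'(y_i)-h(y_i-\delta),\qquad V_i=h(y_i'+\delta)-h'(y_i').
\]
Up to a negligible error in total variation, these objects are independent, the increments are Brownian, and $U_i$ and $-V_i$ have a common law that does not depend on $\M$.
\end{lemma}

\begin{proof}
Put $a=\delta/10$, and write $\approx$ for equality up to a negligible error. Since $a\gg r^{2/3}$, \eqref{eq:twosided} lets us restrict the maximum defining $h'(y)$ to $|x-y|\le a/10$, at negligible cost. This remains true if $h$ has a drift of size at most $r^{-1/3}$. By \eqref{eq:path}, the corresponding prelimiting geodesics stay within $a/5$ of $y$. So the restrictions of $\M$ used at points at least $a/2$ apart are independent, up to a negligible error in total variation. It therefore suffices to treat one interval $[y,y']$.

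\emph{Independence.} Define $U^0,V^0$ like $U,V$, with $a$ in place of $\delta$, and let $u,v$ be their characteristic functions. The pair $(U,V)$ is obtained from $(U^0,V^0)$ by adding independent Gaussians of variance $18a$. Let $|\Psi|\le1$ be a function of the increments of $h'$ on $[y,y']$. The variables
\[
h(y-a)-h'(y-2a),\qquad(U^0,\Psi,V^0),\qquad h'(y'+2a)-h(y'+a)
\]
are independent up to a negligible error. Adding the outer two to $U^0$ and $V^0$ produces increments of $h'$, which is Brownian. Hence
\[
v(\xi)\,\EE[e^{i\xi U^0+i\zeta V^0}\Psi]\,u(\zeta)\approx e^{-2a(\xi^2+\zeta^2)}\,\EE\Psi .
\]
In particular $u(\xi)v(\xi)\approx e^{-2a\xi^2}$. Multiplying by $u(\xi)v(\zeta)$, we get
\[
e^{-2a(\xi^2+\zeta^2)}\big(\EE[e^{i\xi U^0+i\zeta V^0}\Psi]-u(\xi)v(\zeta)\EE\Psi\big)\approx0,
\]
uniformly in $\xi,\zeta,\Psi$. The added Gaussians supply the factor $e^{-9a(\xi^2+\zeta^2)}$. By Fourier inversion, the conditional density of $(U,V)$ given the increments is close to the product density, with negligible expected supremum error. Since $\PP(|U|+|V|>1)$ is negligible, independence holds in total variation.

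\emph{The marginals.} Let $\Delta=h'(0)-h(0)$ and $S_0=h(a/2)-h(-a/2)$. The function
\[
\lambda\mapsto\EE[e^{\lambda S_0-a\lambda^2}\Delta]-\lambda^2r
\]
is entire. On the disc of radius $R=a^{-1/2}r^{-\eps}$ it is bounded by $\exp(Cr^{-2\eps})$. On the real diameter it is negligible, by Lemma~\ref{lem:inv} and the Cameron--Martin formula, with an exponent independent of small $\eps$. By the two-constants theorem on each half disc, it is negligible for $|\lambda|\le R/2$ if $\eps$ is small. So $\EE[e^{i\xi S_0}\Delta]\approx-\xi^2re^{-a\xi^2}$ for $|\xi|\le R/2$.

Let $S=h'(a)-h'(-a)$. The variable $S-S_0$ is the sum of $h'(a)-h(a/2)$ and $h(-a/2)-h'(-a)$. These are nearly independent of each other and of $(S_0,\Delta)$. As above, the product of their characteristic functions is $\approx e^{-a\xi^2}$. Hence $\EE[e^{i\xi S}\Delta]\approx-\xi^2re^{-2a\xi^2}$. Writing $h'(a)-h(0)=h'(a)-h'(0)+\Delta$, we find
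\[
-iu'(\xi)v(\xi)\approx\EE\big[e^{i\xi S}(h'(a)-h(0))\big]\approx(2ia\xi-\xi^2r)e^{-2a\xi^2}.
\]
Divide by $uv$ and integrate. For $|\xi|\le R/2$ this gives $u(\xi)\approx\exp(-a\xi^2-ir\xi^3/3)\approx v(-\xi)$. The added Gaussians make larger frequencies negligible, and Fourier inversion completes the proof.
\end{proof}

\subsection{Interpolation with the directed landscape}

Under the $\sigma$-finite measure $\QQ$, let $h$ be a two-sided Brownian motion of variance $2$, with $h(0)$ distributed as Lebesgue measure. Let $h$, $\M$ and $\LL$ be independent.

\begin{proposition}\label{prop:swap}
For each $t>0$, the law of $(h,\mathcal K_th)$ under $\QQ$ is the same for $\M$ as for $\LL$.
\end{proposition}

\begin{proof}
Let $\ell$ and $-g$ be wedge functions, and let $\zeta$ be an independent uniform variable on $[0,\eps]$. Define
\[
\ell_s(x)=\zeta+\max_z\{\ell(z)+\LL(z,0;x,s)\},\qquad g_s(x)=\min_z\{g(z)-\M(x,s;z,t)\},
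\]
with $\ell_0=\zeta+\ell$ and $g_t=g$. Put $q(s)=\QQ(\ell_s\le h\le g_s)$. This equals $\EE(\inf(g_s-h)-\sup(\ell_s-h))^+$ with $h(0)=0$, which is finite and continuous on $[0,t]$. We will show that
\begin{equation}\label{eq:step}
|q(s+r)-q(s)|\le r^{6/5-o(1)},
\end{equation}
uniformly for $s$ in compact subsets of $(0,t)$. Then $q$ is constant. Now $q(0)=\QQ(\zeta+\ell\le h,\ \mathcal K_th\le g)$, while $q(t)$ does not involve $\M$. Letting $\eps\to0$ identifies all finite-dimensional distribution functions, and proves the proposition.

\emph{Two pairs.} Abbreviate $\ell=\ell_s$ and $g=g_{s+r}$. Both $q(s)$ and $q(s+r)$ have the form $\QQ(E)$, where $E=\{\ell\le h^-,\ h^+\le g\}$ and the pair $(h^-,h^+)$ is independent of $(\ell,g)$. For $q(s)$, we have $h^-=h$, and $h^+$ is its evolution by $\M$ across $[s,s+r]$. For $q(s+r)$, we have $h^+=h$ and
\[
-h^-(x)=\max_y\{-h(y)+\LL(x,s;y,s+r)\}.
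\]
The Airy sheet is symmetric in law in its two arguments \cite{DV}, so Lemma~\ref{lem:burke} applies to both pairs. In the second pair, the change of sign exchanges the roles of $U$ and $-V$. Consequently, consider a path that follows $h^-$ on some intervals and $h^+$ on others, switching across gaps of length $\delta$. For a deterministic pattern, its law is the same for both pairs, up to a negligible error.

Put $L=\log^2(1/r)$ and $\omega=(\delta L)^{1/2}$. Let $\Omega$ be the event that the following hold.
\begin{itemize}
\item On $[-2L,2L]$, we have $|h^+-h^-|\le\omega$, and each of $h^\pm,\ell,g$ varies by at most $\omega$ over distance $2\delta$.
\item $\ell(0)\ge-L$ and $g(0)\le L$.
\item For $|x|\ge L-1$, we have $|h^\pm(x)-h(0)|\le|x|$, $\ell(x)\le-|x|^{3/2}$ and $g(x)\ge|x|^{3/2}$.
\end{itemize}
This event does not involve $h(0)$. By Corollary~\ref{cor:diff} and \eqref{eq:twosided}, it fails with probability $O(e^{-cL})$. The values of $h(0)$ allowed by $E$ form an interval whose length is bounded in $L^2$. So $\QQ(E\setminus\Omega)=O(e^{-cL})$.

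\emph{An exploration.} Let $x_0<\dots<x_J$ be a grid of mesh $\delta$ spanning $[-L,L]$. Define signs recursively. Put $e_0=-$ and $H_j=h^{e_j}(x_j)$, and let $e_{j+1}=+$ exactly when $H_j\ge g(x_j)-4\omega$. Call the cell $[x_j,x_{j+1}]$ \emph{upper} if $e_j=e_{j+1}=+$, and \emph{lower} if $e_j=e_{j+1}=-$. Let $E'$ be the event that:
\begin{itemize}
\item $|H_0|\le3L$, and there are at most $2L^3$ plus signs;
\item $h^+\le g$ on upper cells, and $h^-\ge\ell$ on lower cells;
\item $H_j\ge\ell(x_j)+3\omega$ whenever $[x_j,x_{j+1}]$ is not lower.
\end{itemize}
For a fixed sign pattern, the event that this pattern arises and $E'$ holds is determined by $\ell$, $g$ and the path that follows the pattern. There are at most $\exp(CL^4)$ patterns. So $\QQ(E')$ is the same for both pairs, up to a negligible error.

On $\Omega$, the event $E'$ implies $E$. Indeed, the rule for the signs forces $h^+\le g$ on cells that are not upper. The third condition forces $h^-\ge\ell$ on cells that are not lower. The constraints for $|x|\ge L-1$ are automatic.

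For the converse, define
\begin{align*}
A_j&=\{h(x_i)\le g(x_i)+\omega\text{ for all }i,\ \ h(x_j)\ge g(x_j)-7\omega\},\\
A_j'&=\{h\ge\ell-\omega\text{ on }[x_j-L^{-2},x_j+L^{-2}],\ \ h(x_j)\le\ell(x_j)+4\omega\}.
\end{align*}
On $(E\cap\Omega)\setminus E'$, either more than $2L^3$ of the $A_j$ occur, or some $A_j\cap A_j'$ occurs. It remains to bound these two events.

\emph{Few contacts with $g$.} Condition on $g$, and split the indices into residue classes modulo $\lceil L^2\rceil$. Along a class, $h$ is a Gaussian walk with step variance about $2\omega^2L$. A step exceeds $\omega L$ with probability at most $e^{-cL}$. For smaller steps, a shift by $8\omega$ changes the density by a bounded factor. So landing in $[g-7\omega,g+\omega]$ is at most a constant times as likely as landing above $g+\omega$. Apart from large steps, the number of visits to this band before the first overshoot thus has a geometric tail.

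It follows that more than $2L^3$ of the $A_j$ occur with measure $O(e^{-cL})$. Also $\QQ(\bigcup_jA_j)\le8\omega$, by integrating over $h(0)$. Hence $\sum_j\QQ(A_j)\le\omega^{1-o(1)}$.

\emph{No simultaneous contact.} Given $\ell$, $g$ and $h(x_j)$, the event $A_j$ is decreasing in the path $h$, and $A_j'$ is increasing. By the Harris inequality and the independence of $\ell$ and $g$,
\[
\QQ(A_j\cap A_j')\le\QQ(A_j)\,\sup_b\PP(A_j'\mid h(x_j)=b).
\]
By a union bound, we may suppose that $\ell$ comes from a single wedge. The event $A_j'$ confines $\zeta$ to an interval of length $5\omega$. It also requires the increments of $\ell-h$ from $x_j$ to stay below $5\omega$, for distance $L^{-2}$ on both sides.

Near $x_j$, the function $\ell$ is a rescaled parabolic Airy$_2$ process plus an affine function of slope $O(L)$. With Brownian motion in place of the Airy$_2$ process, the requirement on increments has probability at most $\omega^{2-o(1)}$, by the reflection principle and the Cameron--Martin formula. By \cite[Theorem 1.1]{CHH}, an event of small Brownian probability $\eps'$ on a fixed interval has probability at most $\eps'\exp(C(\log1/\eps')^{5/6})$ for the increments of the parabolic Airy$_2$ process. So the supremum above is at most $\omega^{3-o(1)}$.

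Altogether $|\QQ(E)-\QQ(E')|\le\omega^{4-o(1)}=r^{6/5-o(1)}$ for both pairs. This proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be a wedge function, and put $f_j(x)=\max_z\{f(z)-j|x-z|\}$. Consider the event that $|h-f_j|\le1/j$ on $[-j,j]$, and $h(x)\le|x|-j^2/2$ outside this interval. For large $j$ it has finite positive $\QQ$-measure. Conditionally on it, $\mathcal K_th\Rightarrow\mathcal K_tf$ as $j\to\infty$. By Proposition~\ref{prop:swap}, $\mathcal K_tf$ therefore has the law of the KPZ fixed point at time $t$ started from $f$.

We now use \cite[Theorem 1.3]{DZ}. It concerns random operators $\mathcal K_{s,t}$ on rational wedge functions, indexed by rational times. Suppose that they have KPZ fixed point marginals, are independent over disjoint intervals, commute with adding constants, and satisfy $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$ whenever $g\le\mathcal K_{s,r}f$. The theorem states that then $\mathcal K_{s,t}f(y)=\sup_x\{f(x)+\LL(x,s;y,t)\}$ for a directed landscape $\LL$.

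By Proposition~\ref{prop:tight}(iii), the operators defined by $\M$ satisfy these hypotheses. By continuity, $\M$ is a directed landscape. Every subsequence has a further subsequence along which $\M_N$ and $\chi_N$ converge, so the first assertion follows. The second follows from Proposition~\ref{prop:dec} with $\Phi=1$, since $\chi_{\lfloor\lambda N\rfloor}$ is the mean mark of a fork at scale $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:particles}]
Since the initial configuration is nondecreasing,
\[
\sup_{m<n}\{x^N_{km}+G(0,m;tN,n)\}\le X_{kn}(tN)\le\sup_{m<n}\{x^N_{k(m+1)}+G(0,m;tN,n)\}.
\]
For bounded $x$ and $y$, the points $(0,m)$ and $(tN,n)$ have scaled coordinates $(x,0)+o(1)$ and $(y,t)+o(1)$. After centering and scaling, the terms on both sides thus equal $f(x)+\M_N(x,0;y,t)+o(1)$, and Theorem~\ref{thm:main} applies.

It remains to discard large $|x|$. For $m\ge-N$, use \eqref{eq:path} with $v$ so large that its slope exceeds $K$. For $m<-N$, the mean of $G(0,m;tN,n)-tN-(n-m)$ is at most $-c|m|$, whereas $x^N_{km}-m=o(|m|)$ from above. A union bound using \eqref{eq:tails} and Corollary~\ref{cor:diff} removes these terms.
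\end{proof}

\end{document}
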